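\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\gt}{\mathfrak{g}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Cubulated hyperbolic groups in nonarchimedean lattices]{Cubulated hyperbolic groups in lattices over a nonarchimedean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every cubulated hyperbolic group virtually embeds, without distortion, in every cocompact lattice of $\SL_n(k)$, where $k$ is any nonarchimedean local field and $n$ exceeds a bound depending only on the group. In particular, for large $n$, all these lattices contain closed hyperbolic $3$-manifold groups, are incoherent, and have unsolvable membership problem. The proof uses no arithmetic. It rests on a closing theorem for Markov measures on hyperbolic cube complexes.
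\end{abstract}

\maketitle

Throughout, $k$ is a nonarchimedean local field, and a group is called {\em cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a cubulated Gromov-hyperbolic group. There is an integer $n_0$, depending only on $\Gamma$, such that for every $k$, every $n\geq n_0$, and every cocompact lattice $\Lambda<\SL_n(k)$, some finite-index subgroup of $\Gamma$ is isomorphic to an undistorted subgroup of $\Lambda$.
\end{theorem}

\begin{remark}
In characteristic zero, every lattice in $\SL_n(k)$ is cocompact \cite{Tam}. Passing to a finite-index subgroup is necessary, since $\Lambda$ may be torsion-free. Hyperbolicity cannot be dropped either. Indeed, for prime $n$, some cocompact lattices in $\SL_n(k)$ lie in the multiplicative group of a division algebra of degree $n$. In such a lattice the centralizer of each noncentral element is abelian, so there is no copy of the cubulated group $F_2\times\mathbb{Z}$.
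\end{remark}

Douba, Kubrak and Tsouvalas \cite{DKT} found copies of $\mathbb{Z}^2*\mathbb{Z}$ in all lattices of $\SL_3(k)$, and Tsouvalas \cite{Tso} has since constructed many more discrete free products over $k$. The existence of a discrete hyperbolic subgroup of a semisimple group over $k$ that is not virtually free is recorded as an open problem in \cite{Tso}; see \cite{FLSS,But} for the related question about products of trees. Over $\mathbb{R}$, cubulated hyperbolic groups admit Anosov representations \cite{DFWZ}, and many cocompact lattices are known to contain surface groups \cite{KM,Ham,KLM,G2}. Anosov subgroups are of no help over $k$, where they are all virtually free.

Theorem~\ref{thm:main} applies to all closed hyperbolic $3$-manifold groups \cite{KM,BW}, to cocompact arithmetic lattices of simplest type in $\mathrm{SO}(d,1)$ \cite{BHW}, and to finitely presented $C'(1/6)$ groups \cite{Wi04}. Rips \cite{Rips} constructed groups of the last kind containing finitely generated subgroups that are not finitely presented, or whose membership problem is unsolvable. Both properties pass to finite-index subgroups of the ambient group, and we obtain the following.

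\begin{corollary}
There is an absolute constant $n_1$ such that, for all $k$ and all $n\geq n_1$, every cocompact lattice in $\SL_n(k)$ contains
\begin{enumerate}[label=(\roman*)]
\item an undistorted closed hyperbolic $3$-manifold group,
\item a finitely generated subgroup that is not finitely presented, and
\item a finitely generated subgroup with unsolvable membership problem.
\end{enumerate}
\end{corollary}

Part (ii) settles, for cocompact lattices in $\SL_n(k)$ with $n$ large, the analogue of Serre's question on the coherence of $\SL_3(\mathbb{Z})$. Our method needs $n$ to be large. It says nothing about that question itself, nor about whether $\SL_3(\mathbb{Z})$ contains $\mathbb{Z}^2*\mathbb{Z}$ (see \cite{Kap}).

The idea of the proof is to attach to each hyperplane of a cube complex a unipotent matrix, in such a way that crossing hyperplanes give commuting matrices, as in the Tits representation of a right-angled Coxeter group. We record these matrices only to finite precision. Modulo $\Lambda$, the resulting configurations carry an invariant Markov measure, and a closing theorem (Theorem~\ref{thm:closing}) provides a periodic configuration. For trees, the closing theorem is essentially due to Bowen \cite{Bow}. The gluing step in its proof follows Agol \cite{Agol} and depends on Wise's malnormal special quotient theorem \cite{Wi21}.

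We now fix notation. Let $\OO$ be the ring of integers of $k$, let $\pi$ be a uniformizer, and let $\FF=\OO/\pi\OO$ have order $q=|\pi|^{-1}$. The norm $\|g\|$ of a matrix is the largest absolute value of an entry.

We identify a locally finite CAT(0) cube complex $X$ with its set of vertices. A subset is {\em convex} if it is a nonempty intersection of halfspaces. The {\em carrier} $N(H)$ of a hyperplane $H$ is the set of endpoints of edges dual to $H$. We use the $\ell^\infty$ metric: $d(u,v)$ is the largest number of pairwise disjoint hyperplanes separating $u$ from $v$, or equivalently the least number of cube diagonals in a path from $u$ to $v$. Write $A^{+r}$ for the closed $r$-neighborhood of $A$. The following facts are standard; see for instance \cite{Gen,Wi21}. Here $A$, $A'$ and $D$ are convex.
\begin{enumerate}[label=(G\arabic*)]
\item The set $A^{+r}$ is convex. Finitely many pairwise intersecting convex sets have a common vertex (Helly's property).
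\item The {\em gate} $\gt_A(u)$ is the vertex of $A$ separated from $u$ only by hyperplanes that separate $u$ from $A$. The map $\gt_A$ is $1$-Lipschitz, satisfies $d(u,\gt_A(u))=d(u,A)$, and preserves convexity under images and nonempty preimages. If $A\subset A'$, then $\gt_A=\gt_A\circ\gt_{A'}$. Each vertex of $\gt_A(D)$ is at distance $d(A,D)$ from $D$, and $\gt_A(D)=A\cap D$ if $A$ meets $D$.
\item If $X$ is hyperbolic, there is an integer $\delta\geq1$ such that $d(A,D)>\delta$ implies $\diam\gt_A(D)\leq\delta$.
\end{enumerate}
All our complexes are hyperbolic, and we keep the same $\delta$ when passing to convex subcomplexes. Put $b=3\delta+2$. A set $T=A^{+\delta}$ with $A$ convex is called {\em thick}. Since $\gt_A$ moves points of $T$ by at most $\delta$, we get
\begin{equation}\label{eq:thick}
\diam\gt_T(D)\leq3\delta\quad\text{if $T$ is thick and $D$ is convex and disjoint from $T$.}
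\end{equation}
A ball of radius at least $\delta$ is thick, so it follows that
\begin{equation}\label{eq:cap}
\diam(h\cap T^{+1})\leq b\quad\text{if $T$ is thick or a ball, and $h$ is a halfspace missing $T$.}
\end{equation}

For $R\geq1$, an {\em $R$-splitting} of a convex set $K$ is a pair $(A,D)$ of convex sets with $K=A\cup D$ and $d(A\sm D,D\sm A)>R$. Then $A\cap D\neq\emptyset$. Moreover, $(A^{+r},D^{+r})$ is an $R$-splitting of $K^{+r}$, because $\gt_K$ maps $K^{+r}\sm D^{+r}$ into $A\sm D$ and $K^{+r}\sm A^{+r}$ into $D\sm A$. Helly's property gives $A^{+r}\cap D^{+r}=(A\cap D)^{+r}$.

A free cocompact action of a group $\Gamma$ on $X$ is {\em sparse} if, for each hyperplane $H$ and each $\gamma\in\Gamma$, either $\gamma$ preserves both halfspaces of $H$ or $d(N(H),\gamma N(H))>b$.

A {\em system} $\Omega$ on $X$ assigns to each finite convex set $K$ a finite set $\Omega(K)$ and a probability measure $\mu_K$ on it with positive rational weights. It assigns to each inclusion a measure-preserving restriction map, and everything is required to be functorial and $\Gamma$-equivariant. For infinite convex $K$, let $\Omega(K)$ be the inverse limit over the finite convex subsets of $K$. Elements of $\Omega(K)$ are {\em sections over $K$}. We write $\mu$ for all the $\mu_K$ and for their limit on $\Omega(X)$. The system is {\em $R$-Markov} if, for each $R$-splitting $(A,D)$ of a finite convex set $K$, restriction identifies $\Omega(K)$ with the fiber product $\Omega(A)\times_{\Omega(A\cap D)}\Omega(D)$, and
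\[
\mu(\xi)\,\mu(\xi|_{A\cap D})=\mu(\xi|_A)\,\mu(\xi|_D)\qquad(\xi\in\Omega(K)).
\]

\begin{theorem}\label{thm:closing}
Let $\Gamma$ act sparsely on a hyperbolic CAT(0) cube complex $X$, let $\Omega$ be an $R$-Markov system, and let $S\geq0$. Then there are a nonempty finite $\Gamma$-set $\Sigma$ and an equivariant map $\Sigma\to\Omega(X)$ such that, for each convex set $K$ of diameter at most $S$, the induced map $\Sigma\to\Omega(K)$ sends the uniform measure to $\mu_K$.
\end{theorem}

We prove Theorem~\ref{thm:closing} in Section~\ref{sec:closing}. Granting it and a counting claim proved in Section~\ref{sec:extend}, we deduce the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\Gamma$ is infinite. Let it act properly and cocompactly on the CAT(0) cube complex $X$. By \cite{Agol,HW}, a finite-index subgroup acts freely with special quotient, and its quasiconvex subgroups are separable. This applies to the trivial subgroup and to the stabilizer of a halfspace of any hyperplane $H$. The elements $\gamma$ with $d(N(H),\gamma N(H))\leq b$ form finitely many double cosets of that stabilizer. After replacing $\Gamma$ with a finite-index subgroup, we may therefore assume that the action is sparse, that $\Gamma\backslash X$ is special, and that each nontrivial element moves every vertex by more than $b$. Choose, $\Gamma$-invariantly, a coorientation of the hyperplanes and an ordering of the hyperplanes crossing each cube.

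\smallskip
{\em States.} A {\em directed cube} is a cube of positive dimension with a chosen initial vertex; the opposite vertex is terminal. A {\em normal cube path} is a sequence of directed cubes, each starting where the previous one ends, such that every hyperplane of a cube differs from all hyperplanes of the previous cube and is disjoint from at least one of them. By \cite{NR}, any two distinct vertices $u_0,u$ are joined by a unique normal cube path, and it crosses no hyperplane twice. Tracing disjoint hyperplanes backward along the path, we see that each hyperplane of the $i$th cube bounds a halfspace at distance exactly $i$ from $u_0$. In particular, the path has length $d(u_0,u)$.

Consider pairs $(\tau,H)$, where $\tau$ is a directed cube and $H$ crosses $\tau$. Write $(\tau,H)\to(\tau',H')$ if $\tau,\tau'$ is a normal cube path and $H$ is the first hyperplane of $\tau$ disjoint from $H'$. Let $\St$ be the finite set of $\Gamma$-orbits of pairs, and let $\St(H)\subset\St$ consist of the orbits of pairs with second entry $H$. For $s,t\in\St$, put $c_{st}=1$ if some representatives of $s$ and $t$ are related by $\to$, and $c_{st}=0$ otherwise. Hyperplanes related by $\to$ osculate, so specialness and sparseness give
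\begin{equation}\label{eq:zero}
c_{st}=0\quad\text{if $s\in\St(H)$, $t\in\St(H')$, and $H,H'$ are equal or cross.}
\end{equation}
Set $n_0=2|\St|$ and let $n\geq n_0$. Choose linearly independent vectors $\bar v_s\in\FF^n$ and linearly independent covectors $\bar f_s$ with $\bar f_s(\bar v_t)=c_{st}$. For instance, if $e_s,e'_s$ $(s\in\St)$ are part of a basis, take $\bar v_s=e_s$ and $\bar f_s=(e'_s)^*+\sum_tc_{st}e_t^*$.

\smallskip
{\em Configurations.} Let $G=\{g\in\mathrm{GL}_n(k):|\det g|=1\}$ and $U=1+\pi\mathrm{M}_n(\OO)$. A {\em frame} is a coset $\phi U\in G/U$. It determines an $\OO$-lattice $L=\phi\OO^n$, its dual $L^*$, and bases of $L/\pi L$ and $L^*/\pi L^*$. Put $M=2b(b+1)\dim X$.

A {\em configuration} on a convex set $K$ consists of a frame $\phi_uU$, with $\OO$-lattice $L_u$, for each $u\in K$, together with classes
\[
v_{H,s}(u)\in L_u/\pi^{2M}L_u,\qquad f_{H,s}(u)\in L_u^*/\pi^{2M}L_u^*
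\]
for each hyperplane $H$ crossing $K$, each $s\in\St(H)$, and each $u\in K\cap N(H)$. We impose four conditions.
\begin{enumerate}[label=(C\arabic*)]
\item In the frame at $u$, the classes $v_{H,s}(u)$ and $f_{H,s}(u)$ reduce modulo $\pi$ to $\bar v_s$ and $\bar f_s$.
\item If $H,H'$ are equal or cross, then $f_{H,s}(u)\big(v_{H',t}(u)\big)\equiv0\bmod\pi^M$.
\item For each edge $uu'$ of $K\cap N(H)$, the classes $v_{H,s}(u)$ and $v_{H,s}(u')$ agree modulo $\pi^{2M}(L_u+L_{u'})$, and the classes $f_{H,s}(u)$ and $f_{H,s}(u')$ agree modulo $\pi^{2M}(L_u^*+L_{u'}^*)$.
\item If an edge of $K$ from $u$ to $u'$ crosses $H$ with sign $\epsilon=\pm1$, then
\[
\phi_{u'}U=\Big(1+\epsilon\pi^{-1}\sum_{s\in\St(H)}v_{H,s}(u)\otimes f_{H,s}(u)\Big)\phi_uU.
\]
\end{enumerate}
By Lemma~\ref{lem:cube} below, the right side of (C4) is a frame that does not depend on the lifts chosen for the classes. Denote the set of configurations on $K$ by $\mathrm{Conf}(K)$.

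We claim that if $K\subset K'$ are finite convex sets and $K$ is thick or a single vertex, then all configurations on $K$ have the same positive number of extensions to $K'$. This is Proposition~\ref{prop:extend}. We continue the proof assuming the claim.

\smallskip
{\em A periodic configuration.} The lattice $\Lambda$ is cocompact in $G$, so it has finitely many orbits of frames, with finite stabilizers. It is finitely generated and linear, hence residually finite. Replacing it with a finite-index subgroup, we may assume that it acts freely on frames. For finite convex $K$, put
\[
\Omega(K)=\Lambda\backslash\mathrm{Conf}(K^{+\delta}).
\]
This set is finite, and it is nonempty by the claim. Give it the uniform measure. By the claim, the restriction maps preserve measure. Each datum and each condition in a configuration concerns a single vertex, edge or square. If $(A,D)$ is a $1$-splitting of $K$, then each cube of $K^{+\delta}$ lies in $A^{+\delta}$ or in $D^{+\delta}$, so $\mathrm{Conf}(K^{+\delta})$ is the corresponding fiber product. The same holds for $\Omega(K)$, since $\Lambda$ acts freely. As all fibers have constant size, $\Omega$ is a $1$-Markov system.

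By Theorem~\ref{thm:closing}, some section over $X$ is fixed by a finite-index subgroup $\Gamma'<\Gamma$. This section is the $\Lambda$-orbit of a configuration on $X$. Using once more that $\Lambda$ acts freely, we obtain a homomorphism $\rho:\Gamma'\to\Lambda$ such that the frames of this configuration satisfy
\[
\phi_{\gamma u}U=\rho(\gamma)\phi_uU\qquad(\gamma\in\Gamma',\ u\in X).
\]

\smallskip
{\em Growth.} We show that every configuration on $X$ satisfies
\begin{equation}\label{eq:growth}
\|\phi_u^{-1}\phi_{u'}\|=q^{d(u,u')}\qquad(u,u'\in X).
\end{equation}
Then $\|\phi_u^{-1}\rho(\gamma)\phi_u\|=q^{d(u,\gamma u)}$. So $\rho$ is injective, and its image is undistorted because $\log\|\cdot\|$ is at most linear in the word length of $\Lambda$.

Let $u\neq u'$, and let $\sigma_1,\dots,\sigma_r$ be the normal cube path from $u$ to $u'$, with vertices $u=u_0,\dots,u_r=u'$. Let $\St_i$ be the union of the sets $\St(H)$ over the hyperplanes of $\sigma_i$; this union is disjoint by sparseness. By Lemma~\ref{lem:cube}, the matrix $\pi\phi_{u_{i-1}}^{-1}\phi_{u_i}$ is integral and reduces to $\sum_{s\in\St_i}\pm\bar v_s\otimes\bar f_s$. Hence $\pi^r\phi_u^{-1}\phi_{u'}$ is integral and reduces to
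\begin{equation}\label{eq:sum}
\sum_{s_1\in\St_1,\dots,s_r\in\St_r}\pm\,c_{s_1s_2}\cdots c_{s_{r-1}s_r}\ \bar v_{s_1}\otimes\bar f_{s_r}.
\end{equation}
Choose a hyperplane $H_r$ of $\sigma_r$. It determines a unique sequence $(\sigma_1,H_1)\to\dots\to(\sigma_r,H_r)$, and thus a nonzero term of \eqref{eq:sum}. The tensors $\bar v_s\otimes\bar f_t$ are linearly independent. So it suffices to show that no other nonzero term has the same $s_1$ and $s_r$.

Such a term lifts to a sequence $(\tau_1,J_1)\to\dots\to(\tau_r,J_r)$ starting at $(\sigma_1,H_1)$, in which $J_i$ is a translate of a hyperplane of $\sigma_i$. The $\tau_i$ form a normal cube path, say with vertices $u=w_0,\dots,w_r$. We check by induction that $d(u_i,w_i)\leq b$. If this holds for $i-1$, sparseness forces $J_i$ to be a hyperplane of $\sigma_i$. The halfspace of $J_i$ not containing $u$ then contains $u_i$ and $w_i$, and misses the ball of radius $i-1$ about $u$. So \eqref{eq:cap} gives $d(u_i,w_i)\leq b$.

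Finally, $(\tau_r,J_r)=\gamma(\sigma_r,H_r)$ for some $\gamma\in\Gamma$. Since $d(u_r,\gamma u_r)\leq b$, we have $\gamma=1$. Uniqueness of normal cube paths gives $\tau_i=\sigma_i$ for all $i$, and then $J_i=H_i$ by descending induction. This proves \eqref{eq:growth}.
\end{proof}

\section{Extending configurations}\label{sec:extend}

We keep the notation of the preceding proof. Say that $\OO$-lattices $(L_w)$, indexed by the vertices of a cube $\sigma$, are {\em split} if there is a decomposition $k^n=V_0\oplus\bigoplus_HV_H$, with $H$ ranging over the hyperplanes of $\sigma$, such that:
\begin{itemize}
\item each $L_w$ is the sum of its intersections with the summands;
\item $L_w\cap V_0$ is constant, and $L_w\cap V_H$ depends only on which side of $H$ contains $w$;
\item $[L_w+L_{w'}:L_w]=q^{|\St(H)|}$ for each edge $ww'$ dual to $H$.
\end{itemize}

\begin{lemma}\label{lem:cube}
Let $u$ be a vertex of a cube $\sigma$. Suppose given a frame $\phi_uU$ and classes $v_{H,s}(u),f_{H,s}(u)$, for all hyperplanes $H$ of $\sigma$, that satisfy {\rm(C1)} and {\rm(C2)}. Then there are frames $\psi_wU$ for $w\in\sigma$, with $\psi_u=\phi_u$ and with $\OO$-lattices $L_w$, such that the following hold.
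\begin{enumerate}[label=(\roman*)]
\item We have $\pi L_u\subset L_w\subset\pi^{-1}L_u$, and $\pi\psi_u^{-1}\psi_w$ reduces to $\sum_H\pm\sum_{s\in\St(H)}\bar v_s\otimes\bar f_s$, where $H$ ranges over the hyperplanes separating $u$ from $w$.
\item The $L_w$ are split, and so are the $L_w^*$.
\item Any vectors and covectors at $w$ that agree with the given ones modulo $\pi^{2M-1}L_u$ and $\pi^{2M-1}L_u^*$ satisfy {\rm(C1)}, {\rm(C2)} and {\rm(C4)} for the frames $\psi$.
\end{enumerate}
Consequently, a configuration on $\sigma$ with the given data at $u$ has frames $\psi_wU$.
\end{lemma}

\begin{proof}
Choose lifts $v_j\in L_u$ and $f_j\in L_u^*$ of the given classes, indexed by the pairs $j=(H,s)$. By sparseness, the states $s$ that occur are distinct, so both families have linearly independent reductions. Choose $x_j\in L_u$ with $f_i(x_j)=\delta_{ij}$, and replace $v_j$ by $v_j-\sum_if_i(v_j)x_i$. By (C2), this changes $v_j$ by an element of $\pi^ML_u$, and now $f_i(v_j)=0$ for all $i,j$. The maps $n_H=\sum_sv_{H,s}\otimes f_{H,s}$ therefore satisfy $n_Hn_{H'}=0$. Put
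\[
\psi_w=\Big(1+\pi^{-1}\sum_H\epsilon_Hn_H\Big)\phi_u,
\]
where $H$ ranges over the hyperplanes separating $u$ from $w$, and $\epsilon_H$ is the sign with which $H$ is crossed from $u$ to $w$. Then (i) is clear.

The $v_j$ span a direct summand of $L_u\cap\bigcap_i\ker f_i$. Let $V_0$ be the span of a complement, and let $V_H$ be the span of the $v_{H,s}$ and $x_{H,s}$. Since $n_H$ maps $x_{H,s}$ to $v_{H,s}$ and kills the other basis vectors, (ii) follows.

The matrices $\psi_w\psi_u^{-1}$ fix all the $v_j$ and $f_j$. The vectors and covectors in (iii) agree with these modulo $\pi^{M-1}L_w$ and $\pi^{M-1}L_w^*$, which gives (C1). Their pairings agree with the original ones modulo $\pi^{2M-1}$, which gives (C2). The matrix in (C4) agrees with $g=1+\epsilon\pi^{-1}n_H$ modulo $\pi^{M-2}\End(L_w)$. As $g^{-1}\in\pi^{-1}\End(L_w)$, it sends $\psi_wU$ to the same frame as $g$ does. This gives (C4). The last assertion follows by induction along edge paths from $u$, using (C3), (i) and (iii).
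\end{proof}

Given $\OO$-lattices $(L_u)$ on a convex set, call a family $y_u\in k^n/L_u$ {\em coherent} if $y_u$ and $y_{u'}$ agree modulo $L_u+L_{u'}$ for every edge $uu'$.

\begin{lemma}\label{lem:coherent}
Let $W\subset W'$ be finite convex sets, and let $(L_u)_{u\in W'}$ be split on each cube. Then the number of coherent extensions to $W'$ of a coherent family on $W$ is positive and depends only on $W$ and $W'$.
\end{lemma}

\begin{proof}
Fix $o\in W$, and add the vertices of $W'\sm W$ in order of increasing edge distance from $o$. When $u$ is added, the neighbors already present are exactly those closer to $o$. They span a cube with $u$, and all other vertices of this cube are present.

If there is one such neighbor, across a hyperplane $H$, there are $q^{|\St(H)|}$ choices for $y_u$. If there are several, work in one summand of the splitting on the cube. In this summand some neighbor $u_1$ has $L_{u_1}=L_u$, which forces $y_u=y_{u_1}$. Let $u_2$ be another neighbor, and let $u_{12}$ be the fourth vertex of the square they span with $u$. Then $L_{u_{12}}=L_{u_2}$ in this summand,\footnote{If $L_{u_1}=L_u$ in a summand, then in that summand the lattice does not change across any edge of the cube parallel to $uu_1$.} so $y_{u_2}=y_{u_{12}}\equiv y_{u_1}$ modulo $L_u+L_{u_2}$. There is thus exactly one choice.
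\end{proof}

\begin{proposition}\label{prop:extend}
Let $K\subset K'$ be finite convex sets, with $K$ thick or a single vertex. Then the number of extensions to $K'$ of a configuration on $K$ is positive and depends only on $K$ and $K'$.
\end{proposition}

\begin{proof}
Refine the chain $K'\cap K^{+j}$, $j\geq0$, to a maximal chain of convex sets. Each step passes from a convex set $K_1$ to $K_2=K_1\cup Z'$. Here $H$ is a hyperplane not crossing $K_1$, and $Z'$ is the parallel copy across $H$ of $Z=K_1\cap N(H)$. Suppose the step lies between $K'\cap K^{+j}$ and $K'\cap K^{+(j+1)}$. By Helly's property, the halfspace of $H$ containing $Z'$ misses $K^{+j}$. So \eqref{eq:cap} gives $\diam Z=\diam Z'\leq b$.

It suffices to count the extensions of a configuration from $K_1$ to $K_2$. The hyperplanes crossing both $K_1$ and $H$ are those crossing $Z$. Let $\JJ$ be the set of pairs $j=(J,t)$, where $J$ crosses $Z$ and $t\in\St(J)$. By sparseness, the states $t$ occurring in $\JJ$ are distinct from one another and from those in $\St(H)$.

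\smallskip
{\em The classes of $H$ on $Z$.} Fix $o\in Z$. For each $J$ crossing $Z$, let $w_J$ be the gate of $o$ in $Z\cap N(J)$, and fix lifts $v_j,f_j$ of the classes of $J$ at $w_J$. By Lemma~\ref{lem:cube}, $L_u\subset\pi^{-b}L_{u'}$ for all $u,u'\in Z$. Hence all lifts of the members of a family satisfying (C3), on a convex subset of $Z$, agree modulo $\pi^{2M-b}L_u$ for each $u\in Z$. The same holds for covectors.

Fix $s\in\St(H)$. Consider a family $(v_{H,s}(u))_{u\in Z}$, with values in $k^n/\pi^{2M}L_u$, that satisfies (C3), and let $v\in L_o$ lift its value at $o$. Since $M\geq2b$, the family satisfies (C2) against the covectors of the hyperplanes crossing $Z$ if and only if
\begin{equation}\label{eq:constraint}
f_j(v)\equiv0\bmod\pi^M\qquad(j\in\JJ).
\end{equation}
In that case, the matrices in (C4) along the edges of $Z$ fix $v$ modulo $\pi^{M-1}$. So (C1) at $o$ implies, edge by edge, that $v\in L_u$ and that (C1) holds at every $u\in Z$. By Lemma~\ref{lem:coherent}, it remains to count the classes $v\in L_o/\pi^{2M}L_o$ that reduce to $\bar v_s$ and satisfy \eqref{eq:constraint}.

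For $J$ crossing $Z$, let $g_J$ be the product of the matrices in (C4) along an edge geodesic from $o$ to $w_J$, formed with the fixed lifts. These lifts are close enough to the local ones that $g_J\phi_oU=\phi_{w_J}U$. Hence, for $j=(J,t)$, the covector $\tilde f_j=f_j\circ g_J$ lies in $L_o^*$ and reduces to $\bar f_t$. The geodesic has at most $b\dim X$ edges and crosses only hyperplanes that separate $o$ from $J$. Expanding the product gives
\[
(\tilde f_j)_{j\in\JJ}=\Theta\,(f_j)_{j\in\JJ},
\]
where the matrix $\Theta$ is unipotent triangular for a suitable ordering of $\JJ$. Each pairing $f_i(v_j)$ has absolute value at most $q^b$, so $\|\Theta\|\leq q^{b(b+1)\dim X}<q^M$.

Condition \eqref{eq:constraint} now says that $(\tilde f_j(v))_j$ lies in $\Theta\pi^M\OO^{\JJ}$. This is a subgroup of $\pi\OO^{\JJ}$ of index $q^{(M-1)|\JJ|}$. The reductions of the $\tilde f_j$ are linearly independent, and they kill $\bar v_s$ by \eqref{eq:zero}. So $(\tilde f_j)_j$ is an affine surjection from the set of lifts of $\bar v_s$ onto $\pi\OO^{\JJ}$. The proportion of classes $v$ satisfying \eqref{eq:constraint} is therefore $q^{-(M-1)|\JJ|}$, whatever the configuration on $K_1$.

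Having chosen the vectors for all $s\in\St(H)$, we choose the covectors in the same way, with the roles of vectors and covectors exchanged. The only change is that $\JJ$ is enlarged by the pairs $(H,t)$, $t\in\St(H)$, with $w_H=o$ and $g_H=1$. Again the number of choices is positive and independent of all earlier choices.

\smallskip
{\em The frames on $Z'$.} These are determined by (C4), applied to the edges from $Z$ to $Z'$. Let $\sigma$ be a cube of $K_2$ crossed by $H$, and apply Lemma~\ref{lem:cube} at a vertex of $\sigma\cap Z$. By part (iii) and induction along edges, the frames on $\sigma\cap Z$, and then those on $\sigma\cap Z'$, are the $\psi_wU$. In particular, the $\OO$-lattices and their duals are split on every cube of $K_2$.

\smallskip
{\em The classes on $Z'$.} For $J=H$, and for each $J$ crossing $Z$, extend the classes of $J$ from $K_1\cap N(J)$ to $K_2\cap N(J)$ subject only to (C3). By Lemma~\ref{lem:coherent}, the number of ways to do this is positive and depends only on $K_1$ and $K_2$. Every instance of (C1), (C2) or (C4) that remains to be checked lies in a cube crossed by $H$, and holds by Lemma~\ref{lem:cube}(iii).
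\end{proof}

\section{Periodic sections}\label{sec:closing}

We prove Theorem~\ref{thm:closing} by cutting $X$ along an orbit of hyperplanes. The main step is to modify the measure so that sections become periodic near these hyperplanes, while the Markov property is retained. Throughout, $\Gamma$ acts sparsely on $X$ and $\Omega$ is an $R$-Markov system. We begin with two consequences of the Markov property.

\begin{lemma}\label{lem:local}
Let $K$ be convex. Every compatible family of sections over the convex subsets of $K$ of diameter at most $R+1$ comes from a unique section over $K$.
\end{lemma}

\begin{proof}
We may assume that $K$ is finite, and we induct on its size. If $\diam K\geq R+2$, two vertices $u,u'\in K$ are separated by disjoint hyperplanes $H_1,\dots,H_{R+2}$, listed from $u$ to $u'$. Let $A$ be the part of $K$ on the side of $H_{R+2}$ containing $u$, and let $D$ be the part on the side of $H_1$ containing $u'$. Then $(A,D)$ is an $R$-splitting by proper subsets, and each subset of $K$ of diameter at most $R+1$ lies in $A$ or in $D$. The claim follows from the inductive hypothesis and the fiber product property.
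\end{proof}

\begin{lemma}\label{lem:gate}
Let $T$ be thick, let $D$ be finite and convex, and let $F$ be a function on $\Omega(D)$. Put $W=T\cap\gt_T(D)^{+(3\delta+R)}$. For every finite convex set $W'$ with $W\subset W'\subset T$, the conditional expectation of $F$ given $\xi|_{W'}$ depends only on $\xi|_W$.
\end{lemma}

\begin{proof}
Replacing $D$ with the convex hull of $D\cup\gt_T(D)$ does not change $\gt_T(D)$. So we may assume that $\gt_T(D)=T\cap D$. Let $C$ be the convex hull of $T\cup D$, and let $p\in C\sm T$. Some halfspace $h$ contains $p$ and misses $T$, and $h$ must meet $D$. By \eqref{eq:thick} applied to $h$, we get $d(\gt_T(p),D)\leq3\delta$. Any halfspace that contains $p$ and misses $D$ must meet $T$, and so contains $\gt_T(p)$. Hence $d(p,D)\leq3\delta$.

It follows that $(T,D')$ is an $R$-splitting of $C$, where $D'=C\cap D^{+(3\delta+R)}$. By (G2), $T\cap D'=W$. Intersect this splitting with a ball containing $D'$ and $W'$, and apply the Markov property.
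\end{proof}

Fix a hyperplane $H$, its stabilizer $P$, and the part $H^-$ of its carrier on one side of $H$. Fix an integer $r\geq\max(\delta,R+1)$, and put $T_0=(H^-)^{+r}$. We call the sets $\gamma T_0$, indexed by $\gamma P\in\Gamma/P$, {\em bands}. Bands are thick. By sparseness, (G2) and (G3),
\begin{equation}\label{eq:bands}
\diam\gt_T(T')\leq\delta+4r\leq5r\quad\text{for distinct bands $T,T'$.}
\end{equation}
For a finite convex set $K$, let $I(K)$ be the finite set of bands meeting $K$. Let $K^*$ be the convex hull of the union of $K^{+r}$ and these bands.

\begin{lemma}\label{lem:hull}
Let $K$ be a finite convex set.
\begin{enumerate}[label=(\roman*)]
\item If $(A,D)$ is an $(R+2\delta)$-splitting of $K$, then $(A^*,D^*)$ is an $R$-splitting of $K^*$, and $A^*\cap D^*=(A\cap D)^*$.
\item With finitely many exceptions, each subset of $K^*$ of diameter at most $R+1$ lies in a band of $I(K)$.
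\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:loc}
p\in\big(K\cap\{\gt_K(p)\}^{+\delta}\big)^*\qquad\text{for all }p\in K^*.
\end{equation}
Put $z=\gt_K(p)$ and $K_0=K\cap\{z\}^{+\delta}$. We must show that every halfspace $h$ containing $p$ meets $K_0^*$. If $d(K,h)\leq r$, then $d(z,h)\leq r$ by (G2), and we are done. Otherwise, $h$ contains a vertex $p'$ of some band $T\in I(K)$. Then $\gt_K(p')\in K\cap T$, and $d(\gt_K(p'),z)\leq\delta$ by (G3). So $T\in I(K_0)$, which proves \eqref{eq:loc}.

(i) By \eqref{eq:loc}, the map $\gt_K$ sends $K^*\sm A^*$ into $(D\sm A)^{+\delta}$, and sends $K^*\sm D^*$ into $(A\sm D)^{+\delta}$. Since it is $1$-Lipschitz, $(A^*,D^*)$ is an $R$-splitting of $K^*$.

Now let $p\in A^*\cap D^*$ and $z=\gt_K(p)$. If $z$ is at distance more than $\delta$ from both $A\sm D$ and $D\sm A$, then \eqref{eq:loc} gives $p\in(A\cap D)^*$. Otherwise, we may assume that $d(z,A\sm D)\leq\delta$. The vertex $z'=\gt_D(p)=\gt_D(z)$ is either equal to $z$ or adjacent to $A\sm D$. In both cases $d(z',D\sm A)>\delta$. Applying \eqref{eq:loc} to $D$ again gives $p\in(A\cap D)^*$. The reverse inclusion is clear.

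(ii) Let $E$ be the union of the sets $\gt_T(K^{+r})$ and $\gt_T(T')$, for $T\in I(K)$ and $T'\in I(K)\sm\{T\}$. It is finite by \eqref{eq:bands}. A subset of $K^*$ of diameter at most $R+1$ that is far enough from $K$ lies in a halfspace $h$ with $d(h,K)>r$ and $d(h,E)>3\delta$. This halfspace meets some band $T\in I(K)$, and we show that $h\cap K^*\subset T$.

If not, some $p\in h\cap K^*$ lies in a halfspace $h'$ missing $T$. Then $h'$ meets $K^{+r}$ or another band of $I(K)$, so $\gt_T(h')$ meets $E$. It also contains $\gt_T(p)$, which lies in $h$. This contradicts \eqref{eq:thick}.
\end{proof}

Let $\nu$ be a $P$-invariant probability measure on $\Omega(T_0)$ with finite support and rational weights. Its translates give a measure $\nu_T$ on $\Omega(T)$ for each band $T$. For finite convex $K$, let $\Omega'(K)$ be the set of sections of $\Omega$ over $K^*$ whose restriction to each band $T\in I(K)$ is an atom of $\nu_T$.

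\begin{proposition}\label{prop:splice}
Suppose that $\nu$ and $\mu$ induce the same measure on $\Omega(W)$ for every convex $W\subset T_0$ of diameter at most $26r$. Then there are measures $\mu'_K$ making $\Omega'$ an $(R+2\delta)$-Markov system. Moreover, if $\diam K\leq r$, the restriction $\Omega'(K)\to\Omega(K)$ sends $\mu'_K$ to $\mu_K$.
\end{proposition}

\begin{proof}
For a band $T$ and a finite convex set $W\subset T$, define a function on $\Omega(X)$ by
\[
\theta_{T,W}(\xi)=\frac{\nu_T(\xi|_W)}{\mu(\xi|_W)},
\]
where we also write $\nu_T$ for the induced measure on $\Omega(W)$. Let $I$ be a finite set of bands, and let $F$ be a function on $\Omega(X)$ depending only on the restriction to a finite convex set $D$. Consider
\begin{equation}\label{eq:int}
\int F\prod_{T\in I}\theta_{T,W_T}\,d\mu
\end{equation}
for finite convex sets $W_T\subset T$.

Fix $T\in I$, and let $F'$ be the product of the factors in \eqref{eq:int} other than $\theta_{T,W_T}$. Let $B$ be a ball containing $\gt_T(D)$ and the sets $\gt_T(T')$ for $T'\in I\sm\{T\}$. Then $F'$ depends only on the restriction to a finite convex set whose image under $\gt_T$ lies in $B$. Put $W=T\cap B^{+4r}$, and note that $3\delta+R\leq4r$. If $W_T\supset W$, then by Lemma~\ref{lem:gate} the integral \eqref{eq:int} equals
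\[
\sum_{\eta\in\Omega(W)}\nu_T(\eta)\,\mathbb{E}_\mu\big[F'\,\big|\,\xi|_W=\eta\big].
\]
The set $W$ does not depend on the sets $W_{T'}$. So \eqref{eq:int} is independent of all the $W_T$ once they are large enough, and its eventual value defines a finite measure $\mu_I$ on $\Omega(X)$. If $B$ has radius $9r$, then $\diam W\leq26r$, so that $\nu_T=\mu$ on $\Omega(W)$. This gives the following rule.
\begin{itemize}
\item[$(\dagger)$] If $\gt_T$ maps $D$ and all bands of $I\sm\{T\}$ into one ball of radius $9r$, then $\int F\,d\mu_I=\int F\,d\mu_{I\sm\{T\}}$.
\end{itemize}

Let $\mu'_K$ be the law of $\xi|_{K^*}$ under $\mu_{I(K)}$. This definition is $\Gamma$-equivariant. If $\diam K\leq r$ and $D=K$, then by \eqref{eq:bands} the rule $(\dagger)$ removes all bands of $I(K)$, one after another. So $\mu'_K$ has mass one and induces $\mu_K$ on $\Omega(K)$.

\smallskip
{\em Compatibility with restriction.} Let $K\subset K'$ and $D\subset K^*$. We remove the bands of $I(K')\sm I(K)$ in order of decreasing distance from $K$. When the turn of $T$ comes, put $K_1=K^{+(d(K,T)-1)}$. This convex set misses $T$, so $\diam\gt_T(K_1)\leq3r$ by \eqref{eq:thick}. Every other remaining band meets $K_1^{+1}$. By \eqref{eq:bands}, the map $\gt_T$ therefore sends these bands and $K^{+r}$ into the ball of radius $9r$ about any vertex of $\gt_T(K_1)$. The preimage of this ball is convex, so it contains $K^*$, and $(\dagger)$ applies. Thus $\mu'_{K'}$ restricts to $\mu'_K$. In particular, every $\mu'_K$ has mass one.

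\smallskip
{\em A formula for $\mu'_K$.} By construction, $\mu'_K$ is carried by $\Omega'(K)$. Using Lemma~\ref{lem:hull}(ii), choose a ball $B_0\supset K$ with two properties. First, distinct atoms of $\nu_T$ differ on $T\cap B_0$ for each $T\in I(K)$. Second, each subset of $K^*$ of diameter at most $R+1$ lies in $B_0$ or in a band of $I(K)$.

Let $B\supset B_0$ be a ball. By Lemma~\ref{lem:local}, a section over $K^*\cap B$ that agrees with an atom of $\nu_T$ on each $T\cap B$, $T\in I(K)$, is determined by its restriction to $K^*\cap B_0$. The same holds for elements of $\Omega'(K)$, so this set is finite. Given $\xi\in\Omega'(K)$, take $F$ in \eqref{eq:int} to be the indicator function of $\xi|_{K^*\cap B_0}$, and take $W_T=T\cap B$. For all large balls $B$, we obtain
\begin{equation}\label{eq:formula}
\mu'_K(\xi)=\mu(\xi|_{K^*\cap B})\prod_{T\in I(K)}\frac{\nu_T(\xi|_T)}{\mu(\xi|_{T\cap B})}.
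\end{equation}
These weights are positive and rational, so $\Omega'$ is a system.

\smallskip
{\em The Markov property.} Let $(A,D)$ be an $(R+2\delta)$-splitting of $K$. We have $I(K)=I(A)\cup I(D)$, and Helly's property gives $I(A\cap D)=I(A)\cap I(D)$. By Lemma~\ref{lem:hull}(i), for each large ball $B$ the pair $(A^*\cap B,D^*\cap B)$ is an $R$-splitting of $K^*\cap B$, with intersection $(A\cap D)^*\cap B$. The fiber product property for $\Omega'$ now follows from that for $\Omega$. The identity for the weights follows from that for $\mu$ and from \eqref{eq:formula}.
\end{proof}

The last ingredient is the following known result.

\begin{theorem}[Wise, Agol]\label{thm:msqt}
Let $P_1,\dots,P_m$ be a malnormal collection of quasiconvex subgroups of a torsion-free cubulated hyperbolic group $\Delta$. There are finite-index subgroups $\dot P_i<P_i$ with the following property. If $P_i'<\dot P_i$ is normal and of finite index in $P_i$ for each $i$, then $\Delta$ has a finite quotient whose kernel meets each $P_i$ exactly in $P_i'$.
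\end{theorem}

Indeed, $\Delta$ is virtually special \cite{Agol}. For suitable $\dot P_i$, the quotient of $\Delta$ by the normal closure of the $P_i'$ is virtually special, hence residually finite, by the malnormal special quotient theorem \cite{Wi21,AGM}. The finite groups $P_i/P_i'$ embed in this quotient by the Dehn filling theorem \cite{Osin}.

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
We induct on the number of cubes of $\Gamma\backslash X$. If $X$ is a single vertex, the statement holds because the weights are rational. Otherwise, choose a hyperplane $H$, put $r=\max(S,\delta,R+1)$, and keep the notation above.

The action of $P$ on $H^-$ is sparse. The quotient has fewer cubes than $\Gamma\backslash X$, since its cubes correspond to the cubes of $\Gamma\backslash X$ crossed by the image of $H$. The assignment $K\mapsto\Omega(K^{+r})$, with neighborhoods taken in $X$, is an $R$-Markov system on $H^-$, and its sections over $H^-$ are the sections of $\Omega$ over $T_0$. Apply the inductive hypothesis to this system, with $26r$ in place of $S$, and let $\nu$ be the resulting measure on $\Omega(T_0)$. Each convex $W\subset T_0$ lies in $\gt_{H^-}(W)^{+r}$, so $\nu$ satisfies the hypothesis of Proposition~\ref{prop:splice}. Let $\Omega'$ be the Markov system which that proposition provides.

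The translates of $H$ are pairwise disjoint. They are the edges of a tree $\mathcal{T}$ on which $\Gamma$ acts without inversions. Each vertex $x$ of $\mathcal{T}$ corresponds to a convex subcomplex $X_x$, and its stabilizer $\Gamma_x$ acts sparsely on $X_x$ with fewer cubes in the quotient. By induction, there are a finite $\Gamma_x$-set $\Sigma_x$ and an equivariant map from $\Sigma_x$ to the sections of $\Omega'$ over $X_x$, which induces $\mu'_{\{u\}}$ at each vertex $u\in X_x$. We make these choices $\Gamma$-equivariantly in $x$.

Let $x_1,x_2$ be the endpoints of the edge $H$ of $\mathcal{T}$. Let $u_1u_2$ be an edge of $X$ dual to $H$, with $u_i\in X_{x_i}$. Restricting a section first to $\{u_i\}^*$ and then to $T_0$ gives a map
\[
\alpha_i:\Sigma_{x_i}\to\operatorname{supp}\nu.
\]
This map does not depend on the edge $u_1u_2$, so it is $P$-equivariant. The maps $\alpha_1$ and $\alpha_2$ send the uniform measures to the same measure, namely the one induced by $\mu'_{\{u_1,u_2\}}$.

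The stabilizers of two distinct edges of $\mathcal{T}$ intersect trivially. Indeed, their intersection preserves the image of one carrier under the gate map to the other, which is a finite set by sparseness and (G3), and $\Gamma$ is torsion-free. So the stabilizers of representatives of the $\Gamma_x$-orbits of edges at $x$ form a malnormal collection of quasiconvex subgroups of $\Gamma_x$.

Choose a finite-index normal subgroup $P'$ of $P$ that acts trivially on $\Sigma_{x_1}$ and $\Sigma_{x_2}$, and is deep enough for Theorem~\ref{thm:msqt} to apply to it and its conjugates at both endpoints. We obtain finite quotients $Q_x$ of the groups $\Gamma_x$, chosen equivariantly in $x$, such that the kernel of $P\to Q_{x_i}$ is $P'$ for $i=1,2$. Replace each $\Sigma_x$ with a disjoint union of copies of $\Sigma_x\times Q_x$, so that all these sets have the same cardinality. The induced measures do not change.

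Now $P/P'$ acts freely on $\Sigma_{x_1}$ and on $\Sigma_{x_2}$, and the fibers of $\alpha_1$ and $\alpha_2$ over each atom have the same size. These fibers are free sets for the stabilizer of the atom in $P/P'$. Hence there is a $P$-equivariant bijection $\beta:\Sigma_{x_1}\to\Sigma_{x_2}$ with $\alpha_2\circ\beta=\alpha_1$. The translates of $\beta$ give a bijection along each edge of $\mathcal{T}$. Let $\Sigma$ be the set of families $(\omega_x)\in\prod_x\Sigma_x$ that are compatible with all these bijections. Then $\Gamma$ acts on $\Sigma$. Since $\mathcal{T}$ is a tree, each projection $\Sigma\to\Sigma_x$ is a bijection.

It remains to assign a section of $\Omega$ to each $\omega\in\Sigma$. Let $K\subset X$ be convex with $\diam K\leq r$. If $K$ meets $X_x$, then $K\subset(K\cap X_x)^*$, so $\omega_x$ determines an element of $\Omega(K)$. The vertices $x$ for which $K$ meets $X_x$ form a subtree of $\mathcal{T}$. If $\gamma H$ is an edge of this subtree, then $K\subset\gamma T_0$, and the two endpoints of that edge determine the same section over $\gamma T_0$. The element of $\Omega(K)$ is therefore independent of $x$.

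These elements are compatible as $K$ varies, so by Lemma~\ref{lem:local} they come from a unique section over $X$. This defines an equivariant map $\Sigma\to\Omega(X)$. Finally, if $\diam K\leq r$ and $u\in K$, then $K\subset\{u\}^*$. The distribution of the restriction to $K$ is thus induced by $\mu'_{\{u\}}$, hence by $\mu'_K$, and it equals $\mu_K$ by Proposition~\ref{prop:splice}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, {\em The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem{AGM} I.~Agol, D.~Groves and J.~Manning, {\em An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~Wise, {\em Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).

\bibitem{BW} N.~Bergeron and D.~Wise, {\em A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

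\bibitem{Bow} L.~Bowen, {\em Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{But} J.~O. Button, {\em Groups acting on products of locally finite trees}, arXiv:2603.06139.

\bibitem{DFWZ} S.~Douba, B.~Fl\'echelles, T.~Weisman and F.~Zhu, {\em Cubulated hyperbolic groups admit Anosov representations}, preprint (2023).

\bibitem{DKT} S.~Douba, D.~Kubrak and K.~Tsouvalas, {\em Ping-pong in the projective plane over a nonarchimedean field}, preprint (2025).

\bibitem{FLSS} D.~Fisher, M.~Larsen, R.~Spatzier and M.~Stover, {\em Character varieties and actions on products of trees}, Israel J. Math. 225 (2018).

\bibitem{Gen} A.~Genevois, {\em Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. 65 (2019).

\bibitem{G2} {\em Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb{R})$}, arXiv:2612.11594.

\bibitem{HW} F.~Haglund and D.~Wise, {\em Special cube complexes}, Geom. Funct. Anal. 17 (2008).

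\bibitem{Ham} U.~Hamenst\"adt, {\em Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. 25 (2015).

\bibitem{KLM} J.~Kahn, F.~Labourie and S.~Mozes, {\em Surface groups in uniform lattices of some semi-simple groups}, arXiv:1805.10189.

\bibitem{KM} J.~Kahn and V.~Markovi\'c, {\em Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{Kap} M.~Kapovich, {\em List of problems on discrete subgroups of Lie groups and their computational aspects}, Contemp. Math. 783 (2023).

\bibitem{NR} G.~Niblo and L.~Reeves, {\em The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998).

\bibitem{Osin} D.~Osin, {\em Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{Rips} E.~Rips, {\em Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

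\bibitem{Tam} T.~Tamagawa, {\em On discrete subgroups of $p$-adic algebraic groups}, in Arithmetical Algebraic Geometry, Harper \& Row, 1965.

\bibitem{Tso} K.~Tsouvalas, {\em Nonarchimedean discrete groups and quasi-isometric doubles of free groups}, arXiv:2610.16291.

\bibitem{Wi04} D.~Wise, {\em Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

\bibitem{Wi21} D.~Wise, {\em The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
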